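\documentclass[11pt,a4paper]{article}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}

\title{The resonant $Q$-curvature problem:\\
Conformal classes without constant $Q$-curvature}
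\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every integer $k\ge1$, we construct a closed Riemannian
four-manifold of total $Q$-curvature $16\pi^2k$ that is not conformal to
any metric of constant $Q$-curvature. Its Paneitz operator is
nonnegative and annihilates only the constants. Thus the existence
theorems of Chang--Yang and Djadli--Malchiodi extend to none of the
resonant values. The examples persist under $C^2$-small perturbations
that preserve the total $Q$-curvature. The proof determines the sign of
the leading coefficient at every critical bubbling configuration.
\end{abstract}

\tableofcontents

\section{Introduction}

At each resonant value of the total curvature, we show that the constant
$Q$-curvature problem in dimension four can have no solution.

Let $(M,g)$ be a closed connected Riemannian four-manifold, and set
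$S_g:=\frac23R_gg-2\Ric_g$. The Paneitz operator and the $Q$-curvature are
\[
 P_gu=\Delta_g^2u-\dv_g(S_g\nabla u),\qquad
 Q_g=\tfrac16\bigl(-\Delta_gR_g+R_g^2-3|\Ric_g|^2\bigr).
\]
They satisfy $P_gu+Q_g=Q_{e^{2u}g}\,e^{4u}$, so
\[
 \kappa_g:=\int_MQ_g\,dV_g
\]
is a conformal invariant. The round sphere has $Q=6$ and
$\kappa=16\pi^2$; several of our references work with $Q/2$. If
$\kappa_g>0$, the class $[g]$ contains a metric of constant $Q$-curvature
exactly when
\begin{equation}\label{eq:main}
 P_gu+Q_g=6e^{4u}
\end{equation}
has a smooth solution. We call $P_g$ \emph{positive} if it is nonnegative
and $\ker P_g=\R$. We call $g$ \emph{resonant} if $\kappa_g=16\pi^2k$ for
an integer $k\ge1$.

Chang and Yang \cite{CY} found a conformal metric of constant
$Q$-curvature when $P_g$ is positive and $\kappa_g<16\pi^2$. Gursky
\cite{Gursky} verified these conditions for classes with positive Yamabe
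invariant and $\kappa_g\ge0$, other than the round sphere. Djadli and
Malchiodi \cite{DM} proved existence for every nonresonant metric with
$\ker P_g=\R$. The corresponding compactness theorems are due to
Malchiodi \cite{Malchiodi} and to Druet and Robert \cite{DR}. A larger
kernel leads to linear constraints on the curvature \cite{Gover}, which
play no role here.

At resonance, existence has been proved under additional conditions on
the Green function of $P_g$. Li, Li and Liu \cite{LLL} treated $k=1$.
Ahmedou and Ndiaye \cite{AN} and Ndiaye \cite{Ndiaye} obtained
Morse-theoretic and topological criteria for general $k$. To our
knowledge, it has remained open, for every $k$, whether $\ker P_g=\R$
alone suffices. The Kazdan--Warner obstruction \cite{KW} does not decide
this question, since it concerns a nonconstant prescribed function.

Our starting point is the work of Ahmedou, Fey, Hu and Zhang
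\cite{AFHZI,AFHZII} on resonant Liouville systems on surfaces. They attach
a leading coefficient to each balanced critical configuration of bubbles.
Its sign tells from which side of the resonance bubbling solutions can
arrive, and its nonvanishing gives compactness at the resonance. The
configurations where it is negative are the critical points at infinity.
We use this idea to design a conformal class in which every solution must
bubble and the sign of the coefficient is known everywhere. Each bubbling
configuration then carries too much mass or too little.

\begin{theorem}\label{thm:main}
For every integer $k\ge1$ there is a closed connected four-manifold $M$
with a smooth metric $g^*$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $P_{g^*}$ is nonnegative and $\ker P_{g^*}=\R$;
\item $\kappa_{g^*}=16\pi^2k$;
\item no metric conformal to $g^*$ has constant $Q$-curvature.
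\end{enumerate}
Moreover, \textup{(i)} and \textup{(iii)} hold for every smooth metric
that satisfies \textup{(ii)} and is sufficiently close to $g^*$ in $C^2$.
\end{theorem}

The role of the leading coefficient goes back to Bahri \cite{Bahri} and to
Chen and Lin \cite{CL}; see also \cite{ABL}. Refined estimates for fourth
order bubbles on a fixed smooth background appear in \cite{AN,LW,WZ}. As
in \cite{AFHZII}, we control concentration by a symmetrized virial
identity, a device found earlier in \cite{OS}. For prescribed scalar
curvature, Malchiodi and Mayer \cite{MM} obtained nonexistence from a
function with one dominant maximum and positive Laplacian at its other
critical points. Section~\ref{sec:5} follows a related plan.

The new difficulty is that \eqref{eq:main} contains no function that we
are free to choose. We create one by oscillating the metric at high
frequency, as in the high-frequency limit of general relativity
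\cite{Burnett}. In the limit, $P_g$ is unchanged and $Q_g$ is replaced by
any smaller function. These metrics are bounded only in $C^2$, so we prove
the sharp expansion of the local mass at that regularity. Since
oscillations only lower $Q$, the favorable sign of the coefficient has to
come from the background. We find it on large covers of a slightly
perturbed arithmetic hyperbolic manifold. Besides standard elliptic theory
and Riemannian geometry, the proof of Theorem~\ref{thm:main} uses Lin's
classification theorem \cite{Lin} and the eigenvalue bound of Bergeron and
Clozel \cite{BC}. Both are stated below.

Section~\ref{sec:2} collects the Green function estimates and defines the
leading coefficient. Section~\ref{sec:3} analyzes blow-up along weakly
convergent metrics. Section~\ref{sec:4} constructs the oscillations and
the background manifold. Section~\ref{sec:5} adds a concentrated source
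and proves Theorem~\ref{thm:main}.

\section{Preliminary}\label{sec:2}

\subsection{Weakly convergent metrics and Green functions}

All metrics are smooth, and $g_E$ is the Euclidean metric. We fix a smooth
nonincreasing function $\chi$, equal to one on $(-\infty,1]$ and to zero
on $[2,\infty)$. Subsequences are not relabeled. By Bochner's formula, the
quadratic form of $P_g$ is
\begin{equation}\label{eq:form}
\begin{aligned}
 E_g(\phi)&=\int_M\bigl[(\Delta_g\phi)^2+S_g(\nabla\phi,\nabla\phi)\bigr]dV_g\\
 &=\int_M\bigl[2|\nabla^2\phi|^2-(\Delta_g\phi)^2
       +\tfrac23R_g|\nabla\phi|^2\bigr]dV_g .
\end{aligned}
\end{equation}
When $P_g$ is positive, we normalize its Green function by
\[
 P_gG(\cdot,y)=16\pi^2\bigl(\delta_y-|M|^{-1}\bigr),\qquad
 \int_MG(\cdot,y)\,dV_g=0.
\]
On $\R^4$ one has $\Delta^2(-2\log|x|)=16\pi^2\delta_0$.

We write $g_i\wto g$ if the metrics $g_i$ are bounded in $C^2$ and
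converge in $C^1$ to the metric $g$. The curvature tensors then converge
weakly-$*$ in $L^\infty$, because they are affine in the second
derivatives of the metric. The same affine dependence holds in
\begin{equation}\label{eq:weakP}
 \int\zeta\,P_gv\,dV_g
 =-\int\langle\nabla\Delta_g\zeta-S_g\nabla\zeta,\nabla v\rangle_g\,dV_g .
\end{equation}
Hence $P_{g_i}v_i\,dV_{g_i}\to P_gv\,dV_g$ as distributions whenever
$v_i\to v$ in $W^{1,1}$.

Along such a sequence, the injectivity radii are bounded below. For nearby
points in a chart, the geodesic equation and Hessian comparison give, for
$d_i:=d_{g_i}$,
\begin{equation}\label{eq:dist1}
 \partial_x\log d_i(x,y)=\frac{g_i(y)[x-y,\cdot\,]}{g_i(y)[x-y,x-y]}+O(1),
 \qquad |\partial_x^2\log d_i(x,y)|\le\frac C{|x-y|^2}.
\end{equation}
Coordinates are \emph{adapted} to $g_i$ at a point if that point is the
origin, $g_i(0)=g_E$ and $\partial g_i(0)=0$. We obtain them from a fixed
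chart by a polynomial map of degree two with bounded coefficients. In
adapted coordinates,
\begin{equation}\label{eq:dist2}
\begin{gathered}
 |\partial^j(g_i-g_E)|\le C|x|^{2-j}\qquad(0\le j\le2),\\
 \partial_x\log d_i(x,y)=\frac{x-y}{|x-y|^2}
   +O\Bigl(|x-y|+\frac{|y|^2}{|x-y|}\Bigr).
\end{gathered}
\end{equation}

The next lemma gives Green function estimates that need only two
derivatives of the metric.

\begin{lemma}\label{lem:green}
Let $g_i\wto g$ on $M$, with $P_g$ positive. Then $P_{g_i}$ is positive
for large $i$. For a small fixed $r_0>0$, the following functions are
bounded in $C^{1,1/3}$, uniformly in $i$ and $y$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G_i(\cdot,y)+2\chi(d_i(\cdot,y)/r_0)\log d_i(\cdot,y)$, where $G_i$
is the Green function of $P_{g_i}$;
\item the mean-zero solution $f_i$ of
$P_{g_i}f_i=\kappa_{g_i}/|M|_{g_i}-Q_{g_i}$.
\end{enumerate}
\end{lemma}

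\begin{proof}
Use the first line of \eqref{eq:form}. The coefficients of $\Delta_{g_i}$
converge uniformly, $S_{g_i}$ converges weakly-$*$, and $H^2$ embeds
compactly in $H^1$. Thus $E_{g_i}\to E_g$ uniformly on bounded subsets of
$H^2$. Since $E_g$ is coercive modulo constants, so is $E_{g_i}$ for large
$i$.

Apply the $L^3$ theory of $\Delta_{g_i}$ twice to
$\Delta_{g_i}^2v=P_{g_i}v+\dv_{g_i}(S_{g_i}\nabla v)$. This gives
\[
 \|v\|_{W^{3,3}}\le C\bigl(\|P_{g_i}v\|_{W^{-1,3}}+\|v\|_{C^1}\bigr).
\]
The embedding $W^{3,3}\subset C^{1,1/3}$ is compact. For mean-zero $v$ and
large $i$ the last term can be omitted, since otherwise \eqref{eq:weakP}
would produce a nonzero mean-zero element of $\ker P_g$.

For (i), take coordinates adapted at $y$ and set
$v_0=-2\chi(|x|/r_0)\log|x|$. By \eqref{eq:dist2}, the vector density
$(\nabla\Delta_{g_i}v_0-S_{g_i}\nabla v_0)\sqrt{\det g_i}$ differs from its
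Euclidean counterpart by $O(|x|^{-1})$, which lies in $L^3$. Hence
$P_{g_i}(G_i(\cdot,y)-v_0)$ is bounded in $W^{-1,3}$, and
$G_i(\cdot,y)-v_0$ is bounded in $C^{1,1/3}$. The gradient of
$\log d_i(\cdot,y)-\log|x|$ is $O(|x|)$ and its Hessian is $O(|x|^{-2})$.
This difference is therefore bounded in $C^{1,1/3}$ as well.

For (ii), let $f_i'$ be the mean-zero solution of
$6\Delta_{g_i}f_i'=R_{g_i}-\text{const}$. It is bounded in $W^{2,s}$ for
every $s<\infty$. The terms $\Delta_{g_i}R_{g_i}$ cancel in
$P_{g_i}(f_i-f_i')$, which is consequently bounded in $W^{-1,3}$.
\end{proof}

With more derivatives of the metric, the regular part is twice
differentiable.

\begin{lemma}\label{lem:regular}
Let $r=d_g(\cdot,y)$. Near $y$,
\[
 P_g(-2\log r)=16\pi^2\delta_y+O(r^{-1}),
\]
uniformly under $C^{10}$ bounds on $g$ and $g^{-1}$. If
$P_gw-16\pi^2\delta_y$ is bounded near $y$, then $w+2\log r$ belongs to
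$W^{4,3}\subset C^{2,2/3}$ near $y$.
\end{lemma}

\begin{proof}
In normal coordinates write $\Ric_y(x,x)=(R/4+Y)r^2$, where $R=R_g(y)$ and
$Y$ is a spherical harmonic of degree two. From
$\sqrt{\det g}=1-\frac16\Ric_y(x,x)+O(r^3)$ we obtain, for $r>0$,
\begin{align*}
 \Delta_g\log r&=2r^{-2}-\tfrac13(R/4+Y)+O(r),\\
 \Delta_g^2\log r&=(R/3+4Y)r^{-2}+O(r^{-1}),\\
 \dv_g(S_g\nabla\log r)&=(R/3+4Y)r^{-2}+O(r^{-1}).
\end{align*}
The terms of order $r^{-2}$ cancel in $P_g\log r$, and the Dirac term is
the Euclidean one. The last assertion follows from interior regularity.
\end{proof}

For a fixed metric with $P_g$ positive, these bounds are uniform in $y$.
By compactness in $C^2$, the value, gradient and Laplacian of
$G(\cdot,y)+2\log d_g(\cdot,y)$ at $y$ depend continuously on $y$.

\subsection{Critical configurations and the leading coefficient}

Let $P_g$ be positive, and let $q$ be a signed measure of total mass
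$16\pi^2k$. We identify smooth measures with their densities. For smooth
$q$ we consider the model equation
\begin{equation}\label{eq:model}
 P_gu+q=6e^{4u}.
\end{equation}

\begin{definition}\label{def:L}
Let $\mathbf x=(x_1,\ldots,x_k)$ consist of distinct points near which $q$
is smooth. Choose $w$ with
\[
 P_gw+q=16\pi^2\sum_{j=1}^k\delta_{x_j},
\]
and set $\psi_j:=w+2\log d_g(\cdot,x_j)$. The configuration $\mathbf x$ is
\emph{critical for $q$} if $\nabla\psi_j(x_j)=0$ for every $j$. Its local
coefficients and its \emph{leading coefficient} are
\[
 \ell_j:=\Delta_g\psi_j(x_j)-\frac{R_g(x_j)}{18},\qquad
 \mathcal L(\mathbf x):=\sum_{j=1}^ke^{2\psi_j(x_j)}\ell_j .
\]
\end{definition}

Adding a constant to $w$ multiplies $\mathcal L$ by a positive number. The
weights $e^{2\psi_j(x_j)}$ express the balance of the bubble scales, and
$\mathcal L$ corresponds to the coefficient $\mathcal L_\infty$ of
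\cite{AFHZII}.

\subsection{The standard bubble}

Set
\[
 U_\eps(x):=\log\frac{2\eps}{\eps^2+|x|^2},\qquad U:=U_1,\qquad
 Z_\eps(x):=\frac{2\eps^2}{\eps^2+|x|^2}.
\]
The metric $e^{2U_\eps}g_E$ is round, $6\int e^{4U_\eps}dx=16\pi^2$, and
$Z_\eps-1$ is a first spherical harmonic. Lin's theorem \cite{Lin} states
that every solution of $\Delta^2v=6e^{4v}$ on $\R^4$ with $e^{4v}\in L^1$
and $v=o(|x|^2)$ is a translate of some $U_\eps$.

We need the following form of nondegeneracy.

\begin{lemma}\label{lem:nondeg}
Let $\phi\in C^1(\R^4)$ satisfy $|\phi(z)|\le C|z|$, $\nabla\phi(0)=0$, and
\[
 \nabla\phi(z)=-\frac3{\pi^2}\int_{\R^4}
 \frac{z-z'}{|z-z'|^2}\,e^{4U(z')}\phi(z')\,dz'.
\]
Then $\phi=0$.
\end{lemma}

\begin{proof}
Up to a constant, $\phi$ is the logarithmic potential of $24e^{4U}\phi$.
Stereographic projection gives $(P_{S^4}-24)\phi=a\delta_\infty$ for some
$a\in\R$. On harmonics of degree $n$, $P_{S^4}$ equals $n(n+1)(n+2)(n+3)$.
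Testing with $Z_1-1$ gives $a=0$, so $\phi$ is a first harmonic. It
vanishes with its gradient at one point, and hence everywhere.
\end{proof}

Define a linear differential operator $\mathcal A_\eps$, from functions to
symmetric tensors, by
\[
 \frac d{dt}\Big|_{t=0}\int\zeta\,
 \bigl(P_{g_E+t\gamma}U_\eps+Q_{g_E+t\gamma}\bigr)dV_{g_E+t\gamma}
 =\int\langle\gamma,\mathcal A_\eps\zeta\rangle\,dx
\]
whenever $\gamma$ or $\zeta$ has compact support. Its coefficients involve
only derivatives of $U_\eps$. Away from the origin they converge smoothly,
as $\eps\to0$, to those of the operator $\mathcal A_0$ defined with
$-2\log|x|$.

The second identity below is a linearized Kazdan--Warner identity. It
shows that oscillations of the metric do not affect the mass of a bubble
to first order.

\begin{lemma}\label{lem:KW}
On $\R^4$,
\[
 \Delta^2Z_\eps=24e^{4U_\eps}(Z_\eps-1),\qquad
 \mathcal A_\eps Z_\eps=3e^{4U_\eps}(Z_\eps-1)\,g_E .
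\]
\end{lemma}

\begin{proof}
The first identity is $P_{S^4}f=24f$ for $f=Z_\eps-1$. For the second,
let $\gamma$ have compact support. The measure
$(P_gU_\eps+Q_g)dV_g$ is the $Q$-curvature measure of $e^{2U_\eps}g$, so we
are varying the round metric $\hat g$ in the direction
$\hat\gamma=e^{2U_\eps}\gamma$. Since $\hat g$ is Einstein,
$\dot Q=\frac16(-\Delta+6)\dot R$. For any smooth $\zeta$ on $S^4$,
\[
 \int\zeta\dot R\,dV_{\hat g}
 =\int\langle\nabla^2\zeta-(\Delta\zeta+3\zeta)\hat g,\hat\gamma\rangle\,dV_{\hat g}.
\]
Taking $\zeta=1$ gives $\int\dot Q=-3\int\tr\hat\gamma$. Taking $\zeta=f$
and using $\nabla^2f=-f\hat g$ gives $\int f\dot Q=0$. The variation of
$Q\,dV$ is $(\dot Q+3\tr\hat\gamma)dV_{\hat g}$. Its integral against
$Z_\eps=1+f$ is therefore $3\int f\tr\hat\gamma\,dV_{\hat g}$.
\end{proof}

\section{Blow-up along weakly convergent metrics}\label{sec:3}

\subsection{Concentration and the first-order profile}

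Let $D\Subset D'$ be concentric coordinate balls, and let $g_i\wto g$ near
$\overline{D'}$. We take $D'$ small compared with the injectivity radii.
For smooth functions $u_i$, set
\[
 \nu_i:=\frac3{8\pi^2}e^{4u_i}dV_{g_i},
\]
so that a standard bubble has mass one. We assume:
\begin{enumerate}[label=(B\arabic*),ref=(B\arabic*)]
\item\label{B1} $P_{g_i}u_i+Q_{g_i}-6e^{4u_i}$ is bounded in $L^\infty(D)$.
\item\label{B2} The masses $\nu_i(D')$ are bounded, and
\[
 u_i=-2\int_{D'}\log d_i(\cdot,y)\,d\nu_i(y)+h_i,
\]
with $\nabla h_i$ bounded in $C^{0,1/3}(D)$.
\end{enumerate}
After extraction, $\nu_i$ converges weakly to a measure $\nu$.

We begin with an estimate for regions of small mass.

\begin{lemma}\label{lem:small}
Suppose that $\nu_i(D')\le C_0$ and that
\[
 |\nabla u_i|\le C_0\Bigl(\frac1r+\int_{D'}\frac{d\nu_i(y)}{|\cdot-y|}\Bigr)
 \qquad\text{on }B_r(x)\subset D'.
\]
There are $\beta_0,C>0$, depending only on $C_0$ and the bounds for the
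metrics, with the following property. If
$B_r(x)\subset\mathcal N\subset D'$ and
$\nu_i(\mathcal N)\le\beta\le\beta_0$, then
\[
 e^{u_i}\le\frac2r\quad\text{on }B_{r/2}(x),\qquad
 r\int_{\mathcal N}\frac{d\nu_i(y)}{|x-y|}\le C\beta^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $(r-|y-x|)e^{u_i(y)}$ attain its maximum over $\overline{B_r(x)}$ at
$y_0$. Suppose that this maximum exceeds one, and set
$s=\frac12e^{-u_i(y_0)}$. Then $B_{2s}(y_0)\subset B_r(x)$ and
$e^{u_i}\le1/s$ on $B_s(y_0)$. The hypothesis gives
$|\nabla u_i|\le C/s$ on $B_{s/2}(y_0)$. Hence
$\nu_i(B_{s/2}(y_0))\ge c>0$, which is impossible for small $\beta_0$.
This proves the first bound. For the second, split the integral at
$|x-y|=\beta^{1/4}r$. Use the first bound inside and the mass bound
outside.
\end{proof}

We next record the virial identity. Center the coordinates at a point of
$D$ and set $X=\chi(|x|/\varrho)x$, with $\varrho$ small. Insert the
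representation in \ref{B2} into $\int\dv_{g_i}(e^{4u_i}X)\,dV_{g_i}=0$ and
symmetrize. This gives
\begin{equation}\label{eq:virial}
 \int\bigl(\tfrac14\dv_{g_i}X+X\cdot\partial h_i\bigr)d\nu_i
 =\iint K_i\,d\nu_i\,d\nu_i,
\end{equation}
where, by \eqref{eq:dist1},
\begin{equation}\label{eq:kernel}
\begin{aligned}
 K_i(x,y)&:=\bigl(X(x)\cdot\partial_x+X(y)\cdot\partial_y\bigr)\log d_i(x,y)\\
 &=\frac{g_i(y)[x-y,X(x)-X(y)]}{g_i(y)[x-y,x-y]}+O(\varrho).
\end{aligned}
\end{equation}
This kernel is uniformly bounded. It equals $1+O(\varrho)$ on
$B_\varrho\times B_\varrho$, and it is $O(\sqrt\varrho)$ if one of the two
points lies outside $B_{\sqrt\varrho}$. If $\sigma=\nu(\{0\})$, then
\begin{equation}\label{eq:virial-limit}
 \int\tfrac14\dv_{g_i}X\,d\nu_i\to\sigma,\qquad
 \iint K_i\,d\nu_i\,d\nu_i\to\sigma^2,
\end{equation}
when first $i\to\infty$ and then $\varrho\to0$.

These facts determine the profile at each concentration point.

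\begin{proposition}\label{prop:profile}
Assume \ref{B2}. Every atom of $\nu$ in $D$ has mass one. Away from the
atoms, $u_i$ is locally bounded above and $\nabla u_i$ is locally bounded
in $C^{0,1/3}$.

Suppose that $0\in D$ is an atom, and use $g$-normal coordinates there.
There are $\varrho_0>0$, scales $\eps_i\to0$, and coordinates adapted to
$g_i$ that converge smoothly to the normal coordinates, such that
$\phi_i:=u_i-U_{\eps_i}$ satisfies
\begin{equation}\label{eq:phi}
 \phi_i(0)=0,\qquad |\nabla\phi_i|\le C\ \text{ on }B_{\varrho_0},\qquad
 \int_{B_{\varrho_0}}e^{4U_{\eps_i}}\phi_i^2\,dx=o(\eps_i^2).
\end{equation}
Moreover, $\limsup_i|\nabla\phi_i(x)|\le C|x|^{1/3}$ on $B_{\varrho_0}$,
and $u_i\to-\infty$ locally uniformly in $D$ away from the atoms.
\end{proposition}

\begin{proof}
The term containing $h_i$ in \eqref{eq:virial} is $O(\varrho)$, so
\eqref{eq:virial-limit} gives $\sigma=\sigma^2$. The bounds away from the
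atoms follow from Lemma~\ref{lem:small}, \ref{B2} and \eqref{eq:dist1}.

Let $0$ be an atom, and let $x_i$ maximize $u_i$ on a small closed ball
about $0$. Then $x_i\to0$ and $\eps=\eps_i:=2e^{-u_i(x_i)}\to0$. Choose
coordinates adapted at $x_i$. They can be taken to converge to the normal
coordinates, since $g_i\to g$ in $C^1$. In these coordinates
$\phi_i(0)=0$ and $\nabla\phi_i(0)=0$.

Set $v_i(z)=u_i(\eps z)+\log\eps\le\log2$. By \ref{B2}, the gradients of
$v_i$ are uniformly bounded. A subsequence converges locally uniformly to
a function $v$ with $e^{4v}\in L^1$ and
\[
 \nabla v(z)=-\frac3{4\pi^2}\int_{\R^4}\frac{z-z'}{|z-z'|^2}e^{4v(z')}dz'.
\]
Here the mass in $|z'|>L$ contributes $O(1/L)$ before the limit. Thus
$\Delta^2v=6e^{4v}$ and $v$ is Lipschitz. Lin's theorem gives $v=U$.

The bubble accounts for the whole atom. Given a small $\beta>0$, we can
therefore choose $L$ and $\varrho_1$ such that, for large $i$,
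\[
 |\nu_i(B_{L\eps})-1|\le\beta,\qquad
 \nu_i(B_{\varrho_1}\setminus B_{L\eps})\le\beta .
\]
Let $L\eps/\beta\le|x|\le\varrho_0:=\beta\varrho_1$, and compute
$x\cdot\nabla u_i(x)$ from \ref{B2}. The ball $B_{L\eps}$ contributes
$-2+O(\beta)$. The annulus contributes $O(\beta^{3/4})$, by
Lemma~\ref{lem:small} with $r=|x|/2$. The exterior and $h_i$ contribute
$O(\beta)$. Fix $\beta$ so that the sum is at most $-7/4$. Integration
along rays gives
\begin{equation}\label{eq:tail}
 e^{4v_i(z)}\le C(1+|z|)^{-7}\qquad(|z|\le\varrho_0/\eps).
\end{equation}
In particular $u_i\to-\infty$ on $\partial B_{\varrho_0}$, and hence
locally uniformly away from the atoms.

By \ref{B2}, \eqref{eq:dist2} and \eqref{eq:tail}, we have on
$B_{\varrho_0}$
\begin{equation}\label{eq:gradrep}
 \nabla u_i(x)=-\frac3{4\pi^2}\int_{B_{\varrho_0}}
 \frac{x-y}{|x-y|^2}e^{4u_i(y)}dy+b_i(x),
\end{equation}
where $|b_i|\le C$ and $|b_i(x)-b_i(0)|\le C(|x|+\eps)^{1/3}$. Indeed,
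replacing the kernel and the volume form by the Euclidean ones costs
\[
 C\int_{B_{\varrho_0}}\Bigl(|x-y|+\frac{|y|^2}{|x-y|}\Bigr)e^{4u_i}dy
 \le C(|x|+\eps),
\]
while $\nabla h_i$ and the contribution of $D'\setminus B_{\varrho_0}$ are
bounded in $C^{0,1/3}$. Integrate \eqref{eq:gradrep} against $e^{4u_i}dx$
over $B_{\varrho_0}$. The left side is a boundary term that tends to zero,
and the double integral vanishes by antisymmetry. Hence $b_i(0)\to0$.

The function $U_\eps$ satisfies \eqref{eq:gradrep} with a remainder
$O(\eps^4)$ in place of $b_i$. Set $\Phi_i(z)=\phi_i(\eps z)/\eps$.
Subtraction gives
\begin{equation}\label{eq:Phi}
 \nabla\Phi_i(z)=-\frac3{\pi^2}\int_{|z'|<\varrho_0/\eps}
 \frac{z-z'}{|z-z'|^2}\,\omega_i\Phi_i\,dz'+b_i(\eps z)+O(\eps^4),
\end{equation}
where $\omega_i=\int_0^1e^{4tv_i+4(1-t)U}dt$. These weights converge
locally uniformly to $e^{4U}$ and are bounded by $C(1+|z|)^{-7}$.

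Suppose that $N_i:=\sup|\nabla\Phi_i|\to\infty$. Since
$|\Phi_i|\le N_i|z|$, a subsequence of $\omega_i\Phi_i/N_i$, extended by
zero, converges in $L^1\cap L^\infty$. By \eqref{eq:Phi},
$\nabla\Phi_i/N_i$ then converges uniformly on the whole rescaled ball.
The limit of $\Phi_i/N_i$ vanishes by Lemma~\ref{lem:nondeg}, contrary to
the definition of $N_i$. Thus $|\nabla\phi_i|\le C$.

Now repeat the argument without normalization. Since $b_i(\eps z)\to0$
locally uniformly, Lemma~\ref{lem:nondeg} gives $\Phi_i\to0$ locally
uniformly. Dominated convergence yields $\int e^{4U}\Phi_i^2\to0$, which
completes \eqref{eq:phi}. Finally, the integral in \eqref{eq:Phi} tends to
zero uniformly. Hence $\nabla\phi_i=b_i+o(1)$, which gives the bound
$C|x|^{1/3}$.
\end{proof}

\subsection{The local mass}

We now compute the first correction to the mass of a bubble. It depends
only on the limiting data, although the curvatures of $g_i$ need not
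converge pointwise.

\begin{theorem}\label{thm:mass}
Assume \ref{B1}--\ref{B2}, and let $0\in D$ be an atom. Suppose that
$u_i-c_i\to w$ locally uniformly away from the atoms for some constants
$c_i$, and that $\psi:=w+2\log d_g(\cdot,0)$ is $C^2$ near $0$. Then
\[
 \nabla\psi(0)=0,\qquad 2\eps_i=e^{c_i+\psi(0)+o(1)}.
\]
If $B\subset D$ is a closed ball about $0$ containing no other atom, then
\begin{equation}\label{eq:mass}
 \nu_i(B)=1+\frac12\Bigl(\Delta_g\psi(0)-\frac{R_g(0)}{18}\Bigr)\eps_i^2
 +o(\eps_i^2).
\end{equation}
\end{theorem}

\begin{proof}
Use the coordinates of Proposition~\ref{prop:profile}, and write
$\eps=\eps_i$ and $r=|x|$. Away from the origin,
$\phi_i-c_i+\log(2\eps)\to\psi$. The functions $\phi_i$ are uniformly
Lipschitz and vanish at $0$. Hence $\log(2\eps)-c_i\to\psi(0)$ and
$\phi_i\to\psi-\psi(0)$ uniformly. The same proposition gives
$|\nabla\psi|\le Cr^{1/3}$, so $\nabla\psi(0)=0$. On compact sets without
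atoms, $e^{4u_i}=O(\eps^4)$.

Fix $\varrho<\varrho_0/2$ and set
\[
 \chi_\varrho:=\chi(r/\varrho),\qquad \zeta:=\chi_\varrho Z_\eps,\qquad
 \gamma_i:=g_i-g_E .
\]
Below, the constants in $O(\cdot)$ are independent of $\varrho$, and
$o(\cdot)$ refers to $i\to\infty$ at fixed $\varrho$. We have
\begin{equation}\label{eq:weights}
 |\partial^j\zeta|\le C\eps^2r^{-2-j},\qquad
 |\partial^{j+1}U_\eps|\le Cr^{-1-j}\qquad(0\le j\le3).
\end{equation}
By \ref{B1},
\begin{equation}\label{eq:tested}
 \int\zeta(P_{g_i}U_\eps+Q_{g_i})\,dV_{g_i}+\int\zeta P_{g_i}\phi_i\,dV_{g_i}
 =6\int\zeta e^{4u_i}dV_{g_i}+O(\eps^2\varrho^2).
\end{equation}
We expand the three integrals.

After integration by parts, the first has the integrand
\[
 \Delta U_\eps\Delta\zeta+S(\nabla U_\eps,\nabla\zeta)-\tfrac16R\Delta\zeta
 +\tfrac16(R^2-3|\Ric|^2)\zeta,
\]
computed with $g_i$. Each monomial contains four derivatives in total,
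with at most two on any factor $\gamma_i$. By \eqref{eq:dist2} and
\eqref{eq:weights}, the part of order at least two in $\gamma_i$ is
$O(\eps^2r^{-2})$. Therefore
\[
 \int\zeta(P_{g_i}U_\eps+Q_{g_i})\,dV_{g_i}
 =6\int\zeta e^{4U_\eps}dx+\int\langle\gamma_i,\mathcal A_\eps\zeta\rangle dx
 +O(\eps^2\varrho^2).
\]
For the second integral use \eqref{eq:weakP}. Replacing $g_i$ by $g_E$
changes the integrand by $O(\eps^2r^{-3}|\nabla\phi_i|)$, so
\[
 \int\zeta P_{g_i}\phi_i\,dV_{g_i}=\int\phi_i\Delta^2\zeta\,dx+O(\eps^2\varrho).
\]
In the third integral write $\zeta=\chi_\varrho+\chi_\varrho(Z_\eps-1)$.
By \eqref{eq:phi} and $\int r^3e^{4U_\eps}dx=O(\eps^3)$,
\begin{align*}
 6\int\zeta e^{4u_i}dV_{g_i}
 ={}&16\pi^2\nu_i(B)\\
 &+6\int\chi_\varrho(Z_\eps-1)e^{4U_\eps}
   \bigl(1+4\phi_i+\tfrac12\tr\gamma_i\bigr)dx+o(\eps^2).
\end{align*}
Since $6\int\chi_\varrho e^{4U_\eps}dx=16\pi^2+o(\eps^2)$, equation
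\eqref{eq:tested} becomes
\begin{align*}
 16\pi^2(\nu_i(B)-1)
 ={}&\int\phi_i\bigl[\Delta^2\zeta-24\chi_\varrho(Z_\eps-1)e^{4U_\eps}\bigr]dx\\
 &+\int\bigl\langle\gamma_i,\bigl[\mathcal A_\eps\zeta
       -3\chi_\varrho(Z_\eps-1)e^{4U_\eps}g_E\bigr]\bigr\rangle dx\\
 &+O(\eps^2\varrho)+o(\eps^2).
\end{align*}
By Lemma~\ref{lem:KW}, both brackets vanish on $B_\varrho$. On the annulus
$\varrho\le r\le2\varrho$, they converge uniformly after division by
$\eps^2$. The factors $\phi_i$ and $\gamma_i$ also converge uniformly.
Consequently,
\[
 \limsup_{i\to\infty}\bigl|16\pi^2\eps^{-2}(\nu_i(B)-1)-I_\varrho\bigr|\le C\varrho,
\]
where
\[
 I_\varrho:=\int_{\varrho\le r\le2\varrho}
 \Bigl[(\psi-\psi(0))\,\Delta^2\frac{2\chi_\varrho}{r^2}
 +\Bigl\langle g-g_E,\mathcal A_0\frac{2\chi_\varrho}{r^2}\Bigr\rangle\Bigr]dx .
\]

The two kernels in $I_\varrho$ are $O(4)$-invariant and have the form
$\varrho^{-6}F(x/\varrho)$. As $\varrho\to0$, only the quadratic Taylor
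terms of $\psi$ and $g$ remain. The limit is an invariant linear function
of $\nabla^2\psi(0)$ and of the curvature tensor at $0$. Thus
\[
 \lim_{i\to\infty}16\pi^2\eps^{-2}(\nu_i(B)-1)=a_1\Delta_g\psi(0)+a_2R_g(0)
\]
with universal constants $a_1,a_2$.

The distribution $\Delta^2(2\chi_\varrho r^{-2})$ is the sum of its
restriction to the annulus and $-8\pi^2\Delta\delta_0$. Pairing it with
the biharmonic function $r^2/8$ gives $a_1=8\pi^2$. To find $a_2$, apply
the formula to the conformal factors of concentrating M\"obius maps of the
round sphere. There $\nu_i(B)=1+O(\eps^4)$ and $w=-2\log\sin(r/2)$. Hence
$\Delta_g\psi(0)=2/3$ and $R_g=12$, which gives $a_2=-a_1/18$.
\end{proof}

\subsection{The alternative at resonance}

Summing the local masses shows that nonexistence for the model equation
passes to the approximating metrics.

\begin{proposition}\label{prop:alternative}
Let $g_i\wto g$ on $M$, with $P_g$ positive and $\kappa_{g_i}=16\pi^2k$.
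Suppose that $Q_{g_i}dV_{g_i}\to q\,dV_g$ as distributions, with $q$
smooth. If \eqref{eq:main} is solvable for every $g_i$, then either
\eqref{eq:model} has a solution, or $\mathcal L(\mathbf x)=0$ at some
configuration $\mathbf x$ that is critical for $q$.
\end{proposition}

\begin{proof}
Let $u_i$ be the solutions. Then $\nu_i(M)=k$ and
\[
 u_i=c_i+\int_MG_i(\cdot,y)\,d\nu_i(y)+f_i .
\]
By Lemma~\ref{lem:green}, \ref{B1}--\ref{B2} hold on all small coordinate
balls, and $u_i-c_i$ is bounded in $W^{1,3}$. By
Proposition~\ref{prop:profile}, a subsequence of $u_i-c_i$ converges to a
function $w$ in $C^1$ away from the finitely many atoms of $\nu$. It
therefore converges in $W^{1,1}(M)$, and \eqref{eq:weakP} gives
$P_gw+q=16\pi^2\nu$.

If there are no atoms, the mass constraint shows that $c_i$ has a finite
limit $c$. Then $w+c$ solves \eqref{eq:model}, and it is smooth by
elliptic regularity.

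Otherwise, $c_i\to-\infty$ and $\nu=\sum_{j=1}^k\delta_{x_j}$ with distinct
points $x_j$. The functions $\psi_j$ are $C^2$ near $x_j$ by
Lemma~\ref{lem:regular}. Theorem~\ref{thm:mass} shows that $\mathbf x$ is
critical. The mass outside fixed balls about the atoms is $O(e^{4c_i})$.
Summing \eqref{eq:mass}, we obtain
\[
 k=\nu_i(M)=k+\tfrac18e^{2c_i}\bigl(\mathcal L(\mathbf x)+o(1)\bigr).
\]
Hence $\mathcal L(\mathbf x)=0$.
\end{proof}

\section{High-frequency perturbations and hyperbolic covers}\label{sec:4}

\subsection{Lowering the curvature}

A \emph{wave system} on $(M,g)$ is a finite family of pairs
$(\theta_l,\tau_l)$. Here $\tau_l$ is a smooth symmetric two-tensor,
$\theta_l$ is a smooth function near $\supp\tau_l$, and
\[
 d\theta_l\ne0,\qquad \tr_g\tau_l=0,\qquad \tau_l(\nabla\theta_l,\cdot)=0 .
\]
We also require that the sets $|d\theta_l|(\supp\tau_l)$ be pairwise
disjoint. This can be arranged by multiplying the $\theta_l$ by constants.

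Let $\vartheta$ be one of the phases $\theta_l$, $2\theta_l$ or
$\theta_l\pm\theta_{l'}$ with $l\ne l'$. Let $a$ be a fixed smooth
amplitude supported in $\supp\tau_l$, and also in $\supp\tau_{l'}$ in the
last case. Since $d\vartheta\ne0$ there, integration by parts gives
\begin{equation}\label{eq:osc}
 \Bigl|\int e^{\mathrm i\Lambda\vartheta}af\,dV_g\Bigr|
 \le C_j\Lambda^{-j}\|f\|_{W^{j,1}}\qquad(j\ge0,\ \Lambda\ge1).
\end{equation}
The same holds for contractions of tensors, and with the same constants
after lifting the waves to any finite cover.

Set
\[
 \gamma_\Lambda:=\sum_l\cos(\Lambda\theta_l)\,\tau_l .
\]
Then $\tr_g\gamma_\Lambda=0$ and
$\dv_g\gamma_\Lambda=\sum_l\cos(\Lambda\theta_l)\dv_g\tau_l=O(1)$. The
first variations of the curvatures in this direction are
\begin{equation}\label{eq:variation}
\begin{aligned}
 \dot\Ric&=\sum_l\Bigl[\tfrac12\Lambda^2|d\theta_l|^2\cos(\Lambda\theta_l)\tau_l
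      +\Lambda\sin(\Lambda\theta_l)\sigma_l\Bigr]+O(1),\\
 \dot R&=\Lambda\sum_l\sin(\Lambda\theta_l)\tr_g\sigma_l+O(1),
\end{aligned}
\end{equation}
with smooth tensors $\sigma_l$ supported in $\supp\tau_l$ and independent
of $\Lambda$.

Waves of amplitude $\Lambda^{-2}$ realize every function below $Q_g$ as a
weak limit of $Q$-curvatures.

\begin{lemma}\label{lem:lower}
Let $q\in C^\infty(M)$ satisfy $q<Q_g$. There are metrics $g_i\wto g$ with
$\kappa_{g_i}=\int_Mq\,dV_g$ such that $Q_{g_i}dV_{g_i}\to q\,dV_g$ as
distributions.
\end{lemma}

\begin{proof}
Choose smooth functions $\chi_l$, supported in small charts, with
$\sum_l\chi_l^2=1$. Let $\theta_l$ be suitable multiples of coordinate
functions. Let $\hat\tau_l$ be a trace-free symmetric tensor of unit norm
in the $l$th chart that annihilates $\nabla\theta_l$. Set
$\tau_l=4\chi_l(Q_g-q)^{1/2}|d\theta_l|^{-2}\hat\tau_l$.

For $t\in[0,2]$, put $g_{\Lambda,t}=g+t\Lambda^{-2}\gamma_\Lambda$. Then
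$g_{\Lambda,t}\wto g$ as $\Lambda\to\infty$, and \eqref{eq:variation} gives
\[
 \Ric_{g_{\Lambda,t}}=\Ric_g+\frac t2\sum_l|d\theta_l|^2\cos(\Lambda\theta_l)\tau_l
 +O(\Lambda^{-1}),\qquad R_{g_{\Lambda,t}}=R_g+O(\Lambda^{-1}).
\]
For every metric,
\begin{equation}\label{eq:weakQ}
 \int\zeta Q\,dV=\frac16\int\bigl[-R\Delta\zeta+(R^2-3|\Ric|^2)\zeta\bigr]dV .
\end{equation}
By \eqref{eq:osc}, the $Q$-curvature measures therefore converge, uniformly
in $t$, to the measure with density
\[
 Q_g-\frac{t^2}{16}\sum_l|d\theta_l|^4|\tau_l|^2=Q_g-t^2(Q_g-q).
\]
Its integral is strictly decreasing in $t$. The intermediate value theorem
gives $t_\Lambda\to1$ with $\kappa_{g_{\Lambda,t_\Lambda}}=\int_Mq\,dV_g$.
\end{proof}

\subsection{A uniform spectral gap on a tower of covers}

Consider the quadratic form $x_1^2+\cdots+x_4^2-\sqrt2\,x_5^2$ over
$\mathbb Z[\sqrt2]$. Its integral special orthogonal group acts
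cocompactly on $\HH^4$. A nested sequence of torsion-free principal
congruence subgroups with trivial intersection gives a closed hyperbolic
manifold $(N,g_0)$ and finite normal covers $N_m\to N$ whose injectivity
radii tend to infinity.

We use the following theorem of Bergeron and Clozel \cite{BC}, which rests
on Arthur's work on the automorphic spectrum of orthogonal groups.
\emph{If $n\ge4$, every n\nobreak onzero eigenvalue of $-\Delta$ on functions on a
closed congruence hyperbolic $n$-manifold defined by a quadratic form over
a totally real field is at least $n-2$.} Thus
\begin{equation}\label{eq:BC}
 \lambda_1(N_m)\ge2\qquad\text{for every }m.
\end{equation}
For a hyperbolic metric, $Q=6$ and $P=(-\Delta)(-\Delta-2)$. Hence
$P_{g_0}\ge0$ on each $N_m$, but the kernel may contain nonconstant
functions.

Waves of much smaller amplitude remove this kernel on all the covers at
once.

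\begin{proposition}\label{prop:gap}
There are metrics $g_\Lambda$ on $N$, converging to $g_0$ in $C^{10}$ as
$\Lambda\to\infty$, and constants $c_\Lambda>0$ such that
\[
 E_{g_\Lambda}(\phi)\ge c_\Lambda\inf_{c\in\R}\|\phi-c\|_{L^2(N_m)}^2
\]
for all large $\Lambda$, all $m$, and all $\phi\in H^2(N_m)$.
\end{proposition}

\begin{proof}
For a wave system on $(N,g_0)$, write $\xi_l=\nabla\theta_l$ and define
\[
 \mathcal B(v):=\frac18\sum_l\Bigl[4|\xi_l|^2|\tau_lv|^2
 +2\langle\xi_l,v\rangle^2|\tau_l|^2-\tfrac23|\xi_l|^2|\tau_l|^2|v|^2\Bigr].
\]
We first choose the waves so that $\mathcal B$ is positive definite. The
$l$th bracket has trace $\frac{10}3|\xi_l|^2|\tau_l|^2$. Fix a point and an
orthonormal basis $(e_a)$ there. Take twelve local waves whose values at
that point are
\[
 \xi=e_a,\qquad \tau=e_b\otimes e_c+e_c\otimes e_b
 \qquad(b<c,\ a\notin\{b,c\}).
\]
The sum of their brackets is invariant under signed permutations of the
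basis and has positive trace. It is therefore positive definite at the
point, and nearby. Multiply the twelve tensors by a common cutoff, and
cover $N$ by finitely many such families. Finally, the substitution
$(\theta,\tau)\mapsto(s\theta,\tau/s)$ preserves $\mathcal B$ and lets us
separate the ranges of the $|d\theta_l|$.

Set $A=\Lambda^{-11}$ and $g_\Lambda=g_0+A\gamma_\Lambda$. All constants
below are independent of $m$ and $\Lambda$. Each term in \eqref{eq:form}
contains at most two derivatives of the metric in total. As bilinear forms
on $H^2(N_m)$, we thus have
\[
 E_{g_\Lambda}=E_{g_0}+AE_1+A^2E_2+O(A^3\Lambda^2),\qquad
 \|E_1\|+\|E_2\|\le C\Lambda^2 .
\]
Let $\phi$ have mean zero for $g_0$. By \eqref{eq:BC}, we can write
$\phi=\phi_0+\phi_1$, with Laplace spectra in $[2,3]$ and $(3,\infty)$,
respectively. Put $n_0=\|\phi_0\|_{L^2}$ and $n_1=\|\phi_1\|_{H^2}$. Then
\begin{equation}\label{eq:gap0}
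 \|\phi_0\|_{H^j}\le C_jn_0\quad(j\ge0),\qquad E_{g_0}(\phi)\ge cn_1^2 .
\end{equation}

Every term in $E_1$ contains one oscillating factor. By \eqref{eq:osc} and
\eqref{eq:gap0},
\begin{equation}\label{eq:gap1}
 |E_1(\phi_0,\phi_0)|\le C\Lambda^{-11}n_0^2 .
\end{equation}

Next we show that
\begin{equation}\label{eq:gap2}
 |E_1(\phi_0,\phi_1)|\le Cn_0n_1 .
\end{equation}
Use the first line of \eqref{eq:form}. The variation of the Laplacian is
$-\langle\gamma_\Lambda,\nabla^2\cdot\rangle-\langle\dv\gamma_\Lambda,\nabla\cdot\rangle$,
which has bounded coefficients. The only unbounded coefficients come from
\eqref{eq:variation}. Those of order $\Lambda$ are handled by
\eqref{eq:osc} with $j=1$ and $f=\nabla\phi_0\otimes\nabla\phi_1$. The
terms of order $\Lambda^2$ are
\[
 -\Lambda^2\int\cos(\Lambda\theta_l)|\xi_l|^2\tau_l(\nabla\phi_0,\nabla\phi_1)
 =\Lambda^2\int\cos(\Lambda\theta_l)\,\phi_1\dv\bigl(|\xi_l|^2\tau_l\nabla\phi_0\bigr).
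\]
No derivative falls on the phase, because $\tau_l\xi_l=0$. Now
\eqref{eq:osc} with $j=2$ proves \eqref{eq:gap2}.

For $E_2$ use the second line of \eqref{eq:form}. Terms of order
$\Lambda^2$ arise only when both derivatives of the metric fall on the
phases. By \eqref{eq:osc}, their oscillating parts contribute
$O(\Lambda n_0^2)$ to $E_2(\phi_0,\phi_0)$. This includes all products of
different waves. It remains to average the terms of one wave $(\theta,\tau)$
over its phase, with frozen coefficients.

With $v=\nabla\phi_0$, the leading variation of the Hessian is
\[
 \tfrac12\Lambda\sin(\Lambda\theta)
 \bigl(\xi\otimes\tau v+\tau v\otimes\xi-\langle\xi,v\rangle\tau\bigr).
\]
It is trace-free, and its squared norm has average
$\frac18\Lambda^2(2|\xi|^2|\tau v|^2+\langle\xi,v\rangle^2|\tau|^2)$. The
frozen metric has the form $ds^2+h(s)$, with $h(s)$ a flat metric on
$\xi^\perp$. For $\mathsf k=\frac12h^{-1}h'$, its scalar curvature is
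\[
 R=-2(\tr\mathsf k)'-(\tr\mathsf k)^2-\tr(\mathsf k^2).
\]
Since $\tr\mathsf k=O(A^2\Lambda)$, there is no term linear in $A$. The
coefficient of $A^2$ has average $-\frac18\Lambda^2|\xi|^2|\tau|^2$.
Substitution in \eqref{eq:form} gives, for large $\Lambda$,
\begin{equation}\label{eq:gap3}
 E_2(\phi_0,\phi_0)=\Lambda^2\int\mathcal B(\nabla\phi_0)\,dV_{g_0}
 +O(\Lambda n_0^2)\ge c\Lambda^2n_0^2 .
\end{equation}

Combining \eqref{eq:gap0}--\eqref{eq:gap3} and using $A\Lambda^2\to0$, we
obtain
\[
 E_{g_\Lambda}(\phi)\ge\tfrac c2\,n_1^2+(c\Lambda^2-C)A^2n_0^2-CAn_0n_1
 \ge c'\bigl(n_1^2+\Lambda^2A^2n_0^2\bigr)
\]
for large $\Lambda$.
\end{proof}

\subsection{The sign of the coefficient on a large cover}

Define
\[
 G_{\HH}(r):=-2\log\tanh\frac r2-1+\tanh^2\frac r2 .
\]
In the ball model this is $-2\log|y|-1+|y|^2$. By conformal covariance of
the Paneitz operator, it solves $P_{g_0}G_{\HH}=16\pi^2\delta_0$ on
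$\HH^4$. It is positive, $G_{\HH}'<0$, and it decays like $e^{-2r}$
together with its derivatives. Near $r=0$,
\[
 G_{\HH}(r)+2\log r=\log4-1+\tfrac5{12}r^2+O(r^4)
\]
is a smooth function of $r^2$. Since $R=-12$, the corresponding local
coefficient is
\begin{equation}\label{eq:four}
 8\cdot\frac5{12}+\frac{12}{18}=4 .
\end{equation}
For $T\ge1$, set $\Gamma_T(r):=\chi(r-T)G_{\HH}(r)$.

The uniform gap transfers this Green function to the covers.

\begin{lemma}\label{lem:cover}
For every $\beta\in(0,1)$ there are $T\ge1/\beta$ and
$(M,g)=(N_m,g_\Lambda)$ with the following properties. The operator $P_g$
is positive, $\|g-g_0\|_{C^{10}}\le\beta$, and the injectivity radius of
$g$ exceeds $T+2$. For every $y\in M$,
\[
 G(\cdot,y)=\Gamma_T(d_g(\cdot,y))+\zeta_y+\textup{const},\qquad
 \|\zeta_y\|_{C^2(M)}\le\beta .
\]
\end{lemma}

\begin{proof}
Interior estimates give
\begin{equation}\label{eq:interior}
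 \|\zeta\|_{C^2}\le C\bigl(\|\zeta\|_{L^2}+\|P_{g_\Lambda}\zeta\|_{L^3}\bigr)
\end{equation}
on $\HH^4$ and on every $N_m$, with $C$ independent of $m$ and of large
$\Lambda$.

We first work on $\HH^4$. There $-\Delta_{g_0}\ge9/4$, so $E_{g_0}$ is
coercive on $H^2$. The lifted forms $E_{g_\Lambda}$ are then uniformly
coercive for large $\Lambda$. Set
\[
 e_y:=P_{g_\Lambda}\Gamma_T(d_{g_\Lambda}(\cdot,y))-16\pi^2\delta_y .
\]
With $g_0$ in place of $g_\Lambda$, this function is $O(e^{-2T})$ and is
supported in a shell of volume $O(e^{3T})$. For fixed $T$,
Lemma~\ref{lem:regular} and dominated convergence therefore give
\[
 \sup_y\bigl(\|e_y\|_{L^2}+\|e_y\|_{L^3}\bigr)\le Ce^{-T/2}
\]
once $\Lambda$ is large. Let $\tilde\zeta_y\in H^2(\HH^4)$ solve
$P_{g_\Lambda}\tilde\zeta_y=-e_y$. By \eqref{eq:interior}, we can fix first
$T$ and then $\Lambda$ so that $\|\tilde\zeta_y\|_{C^2}\le\beta/2$ for all
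$y$ and $\|g_\Lambda-g_0\|_{C^{10}}\le\beta$.

The map $y\mapsto\tilde\zeta_y\in L^2$ is continuous and equivariant under
$\pi_1(N)$. Since $N$ is compact, the $L^2$ norm of $\tilde\zeta_y$ outside
$B_{T'}(y)$ tends to zero as $T'\to\infty$, uniformly in $y$. In that
region $P_{g_\Lambda}\tilde\zeta_y=0$, so the same holds for its
derivatives, in $L^2$ and in $L^\infty$.

Cut off $\Gamma_T(d_{g_\Lambda}(\cdot,y))+\tilde\zeta_y$ in a shell of unit
width at half the injectivity radius of $(N_m,g_0)$. This defines a
function $\hat G_y$ on $N_m$. Since $|N_m|\to\infty$, the constant function
$|N_m|^{-1}$ tends to zero in $L^2\cap L^3$. Hence
\[
 P_{g_\Lambda}\bigl(G(\cdot,y)-\hat G_y\bigr)\to0
 \quad\text{in }L^2\cap L^3\quad\text{as }m\to\infty,
\]
uniformly in $y$. The gap $c_\Lambda$ in Proposition~\ref{prop:gap} does not
depend on $m$. Thus $G(\cdot,y)-\hat G_y$ tends to zero in $L^2$ modulo
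constants, and then in $C^2$ by \eqref{eq:interior}. Take $m$ large.
\end{proof}

For $p\in M$, set
\begin{equation}\label{eq:q0}
 q_0:=16\pi^2\Bigl(\frac{k+1}{|M|}-\delta_p\Bigr).
\end{equation}
On a large cover, the points of a critical configuration lie far apart, so
each of them inherits the sign in \eqref{eq:four}.

\begin{proposition}\label{prop:sign}
For every $k\ge1$ there are a closed connected four-manifold $(M,g)$ and a
point $p\in M$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $P_g$ is positive and $Q_g>16\pi^2(k+1)/|M|$;
\item every configuration in $M\setminus\{p\}$ that is critical for $q_0$
has $\ell_j>0$ for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:cover} along a sequence $\beta\to0$, and choose $p$
arbitrarily. Since $Q_g\to6$ uniformly and $|M|\to\infty$, (i) holds
eventually.

Take any sequence of critical configurations, and set $x_0=p$. We may use
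$w=\sum_{l=0}^kG(\cdot,x_l)$ in Definition~\ref{def:L}. By
Lemma~\ref{lem:cover} and \eqref{eq:four}, for $1\le j\le k$,
\begin{align}
 0&=\sum_{l\ne j}\nabla\bigl[\Gamma_T(d_g(\cdot,x_l))\bigr](x_j)+O(\beta),
 \label{eq:force}\\
 \ell_j&=4+\sum_{l\ne j}\Delta_g\bigl[\Gamma_T(d_g(\cdot,x_l))\bigr](x_j)+O(\beta).
 \label{eq:ellj}
\end{align}
Let $s$ be the least distance between two of the points $x_0,\ldots,x_k$.
We claim that $s\to\infty$.

Otherwise, pass to a subsequence on which $s$ converges. Consider the
points at distance $O(s)$ from a closest pair. If $\lim s>0$, they converge
to at least two distinct points of $\HH^4$. The other points recede to
infinity and drop out of \eqref{eq:force}. If $s\to0$, divide distances by
$s$ and multiply \eqref{eq:force} by $s$. We obtain at least two distinct
points of $\R^4$, with $-2\log r$ in place of $G_{\HH}$. The other points
again drop out, since $|\Gamma_T'(r)|\le C/r$.

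In both cases the limiting potential has strictly negative derivative.
Hence, at each limiting point other than $x_0$, a combination with positive
coefficients of the unit vectors toward the remaining points vanishes. Let
$o$ be $x_0$ if it belongs to the limiting set, and any point of that set
otherwise. At a point farthest from $o$, all these unit vectors point
strictly into the geodesic ball about $o$, by strict convexity. This
contradiction proves the claim.

The sum in \eqref{eq:ellj} is now $O(e^{-2s})$, so $\ell_j\to4$. Thus (ii)
holds for all sufficiently small $\beta$ in the sequence.
\end{proof}

\section{The concentrated source and nonexistence}\label{sec:5}

\subsection{Critical configurations for the smoothed source}

Fix $k$, and take $(M,g)$ and $p$ from Proposition~\ref{prop:sign}. Choose a
radial function $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and
$\int\rho=1$. In normal coordinates $x$ at $p$, set
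\[
 \mu_\eta:=\eta^{-4}\rho(x/\eta)\,dx,\qquad
 q_\eta:=16\pi^2\Bigl(\frac{k+1}{|M|}-\mu_\eta\Bigr),\qquad
 V_\eta:=\int_MG(\cdot,y)\,d\mu_\eta(y).
\]
For small $\eta>0$, the function $q_\eta$ is smooth, has integral
$16\pi^2k$, and satisfies $q_\eta<Q_g$. Define
\[
 V(z):=-2\int_{\R^4}\log|z-z'|\,\rho(z')\,dz',\qquad W(z):=z\cdot\nabla V(z).
\]
The function $V$ is radial,
$\Delta V=-4\int|z-z'|^{-2}\rho(z')\,dz'<0$, and $W\to-2$ at infinity.
Hence
\begin{equation}\label{eq:W}
 W(z)\le-c\min\{1,|z|^2\}.
\end{equation}
Near $p$, Lemma~\ref{lem:green} and \eqref{eq:dist2} give
\begin{equation}\label{eq:Veta}
 \partial V_\eta(x)=\eta^{-1}\nabla V(x/\eta)+O(1).
\end{equation}
They also give $V_\eta(\eta z)+2\log\eta\to V(z)+\text{const}$ locally
uniformly. This convergence is smooth, by interior estimates for the
rescaled equation. Away from $p$, $V_\eta\to G(\cdot,p)$ smoothly.

The leading coefficient is negative when one point sits at the source and
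positive otherwise.

\begin{lemma}\label{lem:nonzero}
For all sufficiently small $\eta$, one has $\mathcal L(\mathbf x)\ne0$ at
every configuration that is critical for $q_\eta$.
\end{lemma}

\begin{proof}
Take critical configurations along a sequence $\eta\to0$, converging in
$M^k$. We use $w=\sum_jG(\cdot,x_j)+V_\eta$. Let $y$ be one of the limiting
points, and suppose that exactly the points $x_j$, $j\in J$, tend to $y$.

In normal coordinates at $y$, sum the equations
$x_j\cdot\partial\psi_j(x_j)=0$ over $J$. By \eqref{eq:kernel} and
Lemma~\ref{lem:green}, each unordered pair in $J$ contributes $-2+o(1)$.
The regular parts and the points outside $J$ contribute $o(1)$. With
\eqref{eq:Veta}, we obtain
\[
 |J|(|J|-1)=
 \begin{cases}
 o(1),&y\ne p,\\
 \sum_{j\in J}W(x_j/\eta)+o(1),&y=p.
 \end{cases}
\]
By \eqref{eq:W}, $|J|=1$, and $x_j/\eta\to0$ if $x_j\to p$. Thus the
limiting points are distinct.

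If none of them is $p$, they form a critical configuration for $q_0$, and
the local coefficients converge. Proposition~\ref{prop:sign} gives
$\mathcal L>0$ for small $\eta$. If $x_1\to p$, then
\[
 \ell_1=\eta^{-2}\bigl(\Delta V(0)+o(1)\bigr),\qquad \psi_1(x_1)\to+\infty,
\]
while $\ell_j$ and $\psi_j(x_j)$ remain bounded for $j\ne1$. In this case
$\mathcal L\to-\infty$.
\end{proof}

\subsection{Nonexistence for the model equation}

The source forces every solution to concentrate. The same two signs then
contradict the mass constraint.

\begin{proposition}\label{prop:nosolution}
For all sufficiently small $\eta$, the equation $P_gu+q_\eta=6e^{4u}$ has no
solution.
\end{proposition}

\begin{proof}
Suppose that there are solutions $u_\eta$ along a sequence $\eta\to0$. The
associated measures satisfy $\nu_\eta(M)=k$, and
\begin{equation}\label{eq:rep-eta}
 u_\eta=c_\eta+\int_MG(\cdot,y)\,d\nu_\eta(y)+V_\eta .
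\end{equation}
The Green function is bounded below, and $e^{4G(\cdot,p)}\asymp|x|^{-8}$ is
not integrable. By Fatou's lemma $\int e^{4V_\eta}\to\infty$, so
$c_\eta\to-\infty$.

Assumptions \ref{B1}--\ref{B2} hold on small balls away from $p$. By
Proposition~\ref{prop:profile}, $u_\eta-c_\eta$ is locally bounded away
from $p$ and from the atoms, and each atom other than $p$ has mass one.
Consequently,
\[
 \nu_\eta\wto\sigma\delta_p+\sum_{j=1}^{k-\sigma}\delta_{x_j},\qquad
 u_\eta-c_\eta\to(1+\sigma)G(\cdot,p)+\sum_{j=1}^{k-\sigma}G(\cdot,x_j),
\]
where $\sigma\ge0$ is an integer and the $x_j$ are distinct points of
$M\setminus\{p\}$. The second limit is locally uniform away from these
points and $p$.

Fix a small $\varrho_1$ such that the closed ball of radius $2\varrho_1$
about $p$ contains no $x_j$. The identity \eqref{eq:virial} holds near $p$
with $\partial h=\partial V_\eta+O(1)$. Equations
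\eqref{eq:virial-limit} and \eqref{eq:Veta} give
\begin{equation}\label{eq:sigma}
 \sigma^2-\sigma=\lim_{\eta\to0}\int_{B_{\varrho_1}}W(x/\eta)\,d\nu_\eta\le0 .
\end{equation}
Thus $\sigma\in\{0,1\}$.

Suppose first that $\sigma=0$. By Theorem~\ref{thm:mass},
$(x_1,\ldots,x_k)$ is critical for $q_0$. Proposition~\ref{prop:sign} and
\eqref{eq:mass} then show that each of $k$ disjoint balls has mass strictly
greater than one for small $\eta$. This contradicts $\nu_\eta(M)=k$.

Suppose now that $\sigma=1$. By \eqref{eq:W} and \eqref{eq:sigma},
\begin{equation}\label{eq:neck}
 \nu_\eta(\{s\eta\le|x|\le2\varrho_1\})\to0\qquad\text{for every }s>0 .
\end{equation}
Set $\tilde u_\eta(z)=u_\eta(\eta z)+\log\eta$, and use the metrics
$\eta^{-2}g$. In the variable $z$ they converge smoothly to $g_E$.
Assumption~\ref{B1} holds on $D=B_2$, because $\eta^4(Q_g-q_\eta)$ is
bounded. Assumption~\ref{B2} holds with $D'=B_3$, by \eqref{eq:rep-eta} and
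\eqref{eq:dist1}. The rescaled measures converge to $\delta_0$. Moreover,
\eqref{eq:rep-eta} and \eqref{eq:neck} give
\[
 \nabla\tilde u_\eta(z)\to-\frac{2z}{|z|^2}+\nabla V(z)
\]
locally uniformly in $B_2\setminus\{0\}$. Theorem~\ref{thm:mass} therefore
applies with $\psi=V$. If $\eps\to0$ is the bubble scale in the variable
$z$, then
\begin{equation}\label{eq:core}
 \nu_\eta(B_\eta)=1+\tfrac12\Delta V(0)\,\eps^2+o(\eps^2),\qquad
 e^{u_\eta}\le\frac{C\eps}\eta\quad\text{on }\partial B_\eta .
\end{equation}

It remains to show that the rest of $M$ cannot make up this deficit. Let
$\eta\le|x|\le\varrho_1$. Since $|\nabla V_\eta|\le C/|x|$,
Lemma~\ref{lem:small} applies with $r=|x|/2$ and with $\mathcal N$ equal to
the annulus in \eqref{eq:neck}, for $s<1/2$. Differentiating
\eqref{eq:rep-eta} gives
\[
 x\cdot\partial u_\eta(x)=-2+W(x/\eta)+O(s+|x|)+o(1),
\]
uniformly in this range. Choose $s$ and $\varrho_2\le\varrho_1$ small. As
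$W\le0$, the right side is at most $-7/4$ for $\eta\le|x|\le\varrho_2$.
With \eqref{eq:core}, this yields
\[
 e^{u_\eta(x)}\le\frac{C\eps}\eta\Bigl(\frac\eta{|x|}\Bigr)^{7/4}
 \qquad(\eta\le|x|\le\varrho_2).
\]
Integrating this bound, and evaluating it at $|x|=\varrho_2$, we find
\[
 \nu_\eta(B_{\varrho_2}\setminus B_\eta)\le C\eps^4,\qquad
 e^{c_\eta}\le C\eps\eta^{3/4}.
\]
By Theorem~\ref{thm:mass}, a small ball about each of the $k-1$ points
$x_j$ has mass $1+O(e^{2c_\eta})=1+o(\eps^2)$. The remainder of $M$ has mass
$O(e^{4c_\eta})$. Therefore
\[
 \nu_\eta(M)=k+\tfrac12\Delta V(0)\,\eps^2+o(\eps^2)<k
\]
for small $\eta$, which is again a contradiction.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $(M,g)$ from Proposition~\ref{prop:sign}. Fix $\eta$ so small that
Lemma~\ref{lem:nonzero} and Proposition~\ref{prop:nosolution} apply. Since
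$q_\eta<Q_g$, Lemma~\ref{lem:lower} gives metrics with
\[
 g_i\wto g,\qquad \kappa_{g_i}=16\pi^2k,\qquad
 Q_{g_i}dV_{g_i}\to q_\eta\,dV_g .
\]
Let $\mathcal U_i$ be the set of smooth metrics $g'$ with
$\|g'-g_i\|_{C^2}<1/i$ and $\kappa_{g'}=16\pi^2k$.

Every sequence $g_i'\in\mathcal U_i$ has the same three properties, because
\eqref{eq:weakQ} involves only two derivatives of the metric. By
Lemma~\ref{lem:green}, $P_{g_i'}$ is positive for large $i$. Suppose that
\eqref{eq:main} were solvable for infinitely many $g_i'$.
Proposition~\ref{prop:alternative} would then give either a solution of the
model equation for $q_\eta$ or a critical configuration with
$\mathcal L=0$. Proposition~\ref{prop:nosolution} excludes the first
possibility, and Lemma~\ref{lem:nonzero} excludes the second.

Since the sequence was arbitrary, (i)--(iii) hold throughout
$\mathcal U_i$ for all sufficiently large $i$. Set $g^*=g_i$ for one such
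$i$.
\end{proof}

The theorem also shows what happens to the nonresonant solutions near
$g^*$.

\begin{corollary}
Let $g_i\to g^*$ smoothly, with $\kappa_{g_i}\ne16\pi^2k$. For large $i$,
equation \eqref{eq:main} has a solution for $g_i$. Every sequence $u_i$ of
such solutions has a subsequence for which
\[
 6e^{4u_i}dV_{g_i}\wto16\pi^2\sum_{j=1}^k\delta_{x_j},
\]
with distinct points $x_1,\ldots,x_k$.
\end{corollary}

\begin{proof}
For large $i$, the metric $g_i$ is nonresonant and $\ker P_{g_i}=\R$.
Solutions exist by \cite{DM}. Argue as in the proof of
Proposition~\ref{prop:alternative}. If the limiting measure had no atom,
the solutions would converge to a solution for $g^*$, contrary to
Theorem~\ref{thm:main}. By Proposition~\ref{prop:profile}, the limit of
$\nu_i$ is thus a sum of distinct unit atoms, and its total mass is $k$.
\end{proof}

\end{document}
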